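\documentclass[11pt,a4paper]{article}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Asm}{Assumption}
\newtheorem{Rem}{Remark}
\newtheorem{Clm}{Claim}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\sd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}

\title{Extinction and persistence for the two-dimensional\\ stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

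\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behaviour, for every initial state and every viscosity, of the Navier--Stokes equations on the two-dimensional torus driven by white noise on Fourier modes that have a common length and generate $\Z^2$. The laminar states form a finite-dimensional invariant subspace carrying a Gaussian invariant distribution. If the transverse Lyapunov exponent is negative or zero, every solution converges in distribution to this Gaussian. If it is positive, there is exactly one other ergodic measure, its support is an explicit cone, and it attracts every non-laminar initial state. For such forcing, this answers a question of Hairer and Mattingly. Together with their results, it shows that whenever finitely many forced modes generate $\Z^2$, there are at most two ergodic measures and every solution converges in distribution.
\end{abstract}

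\section{Introduction}

When a Markov process leaves a closed set $M_0$ invariant, one wants to know whether the process started elsewhere is attracted to $M_0$ or settles into a different statistical equilibrium. In many models, the theory of stochastic persistence and extinction~\cite{Ben18,HN18,FS26} decides this by the sign of a Lyapunov exponent $\Lambda$ transverse to $M_0$. For fluids, $M_0$ consists of laminar states and the alternative describes the onset of turbulence. The randomly forced Lorenz system is a toy model of this transition. Coti Zelati and Hairer~\cite{CZH21} proved that it has one ergodic measure if $\Lambda<0$ and two if $\Lambda>0$. Bena\"im, Hahn and Tough~\cite{BHT26} then identified the limit of its law in both cases, treating the first with a general criterion that turns almost sure extinction into convergence in distribution.

The problem behind the toy model concerns the two-dimensional Navier--Stokes equations with finitely many randomly forced modes. Hairer and Mattingly~\cite{HM06,HM08} proved unique ergodicity and exponential mixing under two conditions: the forced modes generate $\Z^2$, and they do not all have the same length. When one of these conditions fails, there is a proper invariant subspace, and they asked what happens to solutions that start outside it~\cite[Sec.~5]{HM06}. For modes of a common length, non-uniqueness at small viscosity was recently established by Hairer and Stacy~\cite{HS26} for Galerkin truncations forced at length $5$, and by Liu, Liu and Shi~\cite{LLS26} for the full equations and any length greater than $1$. These results produce a second ergodic measure. They do not say how many there are, nor where the law of a given solution goes.

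\medskip
In this article, we settle both questions when the forced modes have a common length and generate $\Z^2$. The picture obtained for the Lorenz system in~\cite{CZH21,BHT26} turns out to hold, with convergence in distribution, for the untruncated Navier--Stokes equations. We also resolve the critical case $\Lambda=0$. There the law converges to the laminar distribution although almost no trajectory started outside $M_0$ converges to $M_0$, so this case lies outside the framework of~\cite{BHT26}.

The proof starts from a quadratic form $Q$, a combination of energy and enstrophy that is classical in the deterministic theory~\cite{TS02}. We take from~\cite{LLS26} the observation that the cone $\{Q\le0\}$ is forward invariant and gives weak compactness of the transverse directions. There are then three main steps. First, we show that the linearised Euler operators at the forced modes generate, after closure, every finite matrix that is antisymmetric for $Q$. This replaces the bracket computation of~\cite{HM06}, which produces no new direction in our setting. Second, we show that every non-laminar solution enters the cone almost surely. Third, we prove a gradient estimate in a metric that places $M_0$ at infinite distance. The corresponding estimate in the usual metric would imply uniqueness of the invariant distribution, and is therefore false at small viscosity.

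Several tools come from earlier work. Diagonal commutators of linearised Euler operators were used for Galerkin systems in~\cite{BP24}, and the idea that one finite-rank element forces a Lie algebra to be large is familiar from~\cite{Bar99}. We use the quadratic variation argument of~\cite{MP06} and large fast controls as in~\cite{AS05}. Combining compactness with the density of the range of a linearised control map goes back to~\cite{HM06,KNS20}; it was applied to projective processes with non-degenerate noise in~\cite{LLL26,PR26}. The Lyapunov functions built from a corrector follow the finite-dimensional theory of~\cite{Bax91}.

\medskip
Section~\ref{sec:main} states the main result. Section~\ref{sec:counter} shows that it fails when the forced modes do not generate $\Z^2$. The proofs are in Section~\ref{sec:proofs}.

\section{Main result}\label{sec:main}

Let $M$ be the space of real, mean-zero, square-integrable functions on $(\mathbb R/2\pi\Z)^2$, with normalised Lebesgue measure, and set $\|x\|_s=\|(-\Delta)^{s/2}x\|$. Let $Z\subset\Z^2\setminus\{0\}$ be finite with $Z=-Z$. For each pair $\pm k\in Z$, let $g_k,g_{-k}$ be the sine and the cosine of frequency $k$. We consider the vorticity equation
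\begin{equation}\label{eq:NS}
dX_t=(\nu\Delta X_t-\mathcal KX_t\cdot\nabla X_t)\,dt+dW_t,\qquad W_t=\sum_{k\in Z}\sigma_k\beta^k_t\,g_k ,
\end{equation}
where $\nu,\sigma_k>0$, $\mathcal K=(-\partial_2,\partial_1)(-\Delta)^{-1}$ and the $\beta^k$ are independent Brownian motions. We write $X^x_t$ for the solution started at $x\in M$ and $P_t$ for its semigroup.

\begin{Asm}\label{asm}
The set $Z$ generates the group $\Z^2$, and there is $N>1$ such that $|k|^2=N$ for all $k\in Z$.
\end{Asm}

Examples are the eight modes with $|k|^2=5$ and the twelve modes with $|k|=5$ used in~\cite{HS26}. The extinction and persistence sets are
\[
M_0=\{x\in M:-\Delta x=Nx\},\qquad M_+=M\setminus M_0 .
\]
The nonlinearity vanishes on $M_0$. The restriction of~\eqref{eq:NS} to $M_0$ is thus an Ornstein--Uhlenbeck process, with a unique, Gaussian invariant distribution $\mu_0$. Let $\Pi$ be the orthogonal projection onto $M_0$, let $\Pi^\perp=1-\Pi$, and set
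\[
B(x,y)=-\mathcal Kx\cdot\nabla y-\mathcal Ky\cdot\nabla x,\qquad Q(x)=\|x\|^2-N\|x\|_{-1}^2 .
\]

\begin{Def}\label{def:Lambda}
Let $(v_t)$ be the stationary solution with law $\mu_0$ and let $\mathcal J_t$ be the solution operator of $\dot z=\nu\Delta z+\Pi^\perp B(v_t,z)$ on $M_0^\perp$. The \emph{transverse Lyapunov exponent} is the almost sure limit
\[
\Lambda=\lim_{t\to+\infty}\frac1t\log\|\mathcal J_t\| .
\]
\end{Def}

The limit exists and is a finite constant, see~\cite[Thm.~B]{LLS26} or Claim~\ref{clm:rate} below. We denote by $d_{\mathrm{FM}}(\mu,\mu')$ the supremum of $\mu(f)-\mu'(f)$ over all $1$-Lipschitz $f:M\to[-1,1]$, and by $d(x,M_0)=\|\Pi^\perp x\|$ the distance to $M_0$.

\begin{Thm}\label{thm:main}
Let Assumption~\ref{asm} hold and let $\nu>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda<0$ then, for all $x\in M_+$, $X^x_t$ converges to $\mu_0$ in distribution and
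\[
\lim_{t\to+\infty}\frac1t\log d(X_t^x,M_0)=\Lambda\quad\text{almost surely}.
\]
\item If $\Lambda=0$ then, for all $x\in M_+$, $X^x_t$ converges to $\mu_0$ in distribution, but
\[
\limsup_{t\to+\infty}d(X_t^x,M_0)>0\quad\text{almost surely}.
\]
\item If $\Lambda>0$ then there is a unique invariant distribution $\mu_+$ on $M_+$, and $X_t^x$ converges to $\mu_+$ in distribution for all $x\in M_+$. The support of $\mu_+$ is $\{Q\le0\}$. Moreover, there are $C,c,p,\eta>0$ such that $\int d(y,M_0)^{-p}\,d\mu_+(y)<\infty$ and
\[
d_{\mathrm{FM}}(\delta_xP_t,\mu_+)\le C\,d(x,M_0)^{-p}\,e^{\eta\|x\|^2}e^{-ct}\quad\text{whenever }Q(x)<0\text{ and }t\ge0 .
\]
\end{enumerate}
In particular, \eqref{eq:NS} has exactly one ergodic measure if $\Lambda\le0$ and exactly two if $\Lambda>0$.
\end{Thm}

\begin{Cor}\label{cor}
Assume only that $Z$ generates $\Z^2$. Then, for every $\nu>0$, \eqref{eq:NS} has at most two ergodic measures and $X^x_t$ converges in distribution for every $x\in M$.
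\end{Cor}

\begin{Rem}
\begin{enumerate}[label=(\roman*)]
\item Both signs occur. The first identity in~\eqref{eq:z} below gives $\Lambda\le-\nu+C\nu^{-1/2}$ with $C$ independent of $\nu$, while $\Lambda\ge c\nu^{-1/2}$ for small $\nu$ by~\cite[Thm.~B]{LLS26}. We do not address whether $\Lambda$ changes sign only once.
\item Every solution started in $M_+$ enters $\{Q<0\}$ almost surely (Lemma~\ref{lem:entry}). We have no estimate on the entrance time, which is why the rate in (iii) is stated only on this cone.
\end{enumerate}
\end{Rem}

\section{Instructive counterexample}\label{sec:counter}

Forcing a single real mode can produce uncountably many ergodic measures~\cite[Cor.~1.1]{LLS26}. The next example shows that, in Corollary~\ref{cor}, it is also not enough for $Z$ to span $\mathbb R^2$.

\begin{Prop}
Let $n$ be a product of $j$ distinct primes and let $Z=\{(\pm n,0),(0,\pm n)\}$. For small $\nu$, \eqref{eq:NS} has at least $j+1$ ergodic measures.
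\end{Prop}

\begin{proof}
Take $N=n^2$ in the definition of $Q$. For a prime $p$ dividing $n$, the space $M^{(p)}$ of functions with frequencies in $(n/p)\Z^2$ is invariant. After rescaling space, the equation on $M^{(p)}$ is~\eqref{eq:NS} with viscosity $\nu n^2/p^2$ and forced modes of length $p>1$. By~\cite[Thms.~A and~2.1]{LLS26}, for small $\nu$ it has an ergodic measure that gives full mass to $M^{(p)}\cap\{Q<0\}$. If $p\ne p'$, the elements of $M^{(p)}\cap M^{(p')}$ have frequencies in $n\Z^2$ and hence satisfy $Q\ge0$. These $j$ measures are therefore distinct, and they differ from $\mu_0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

Assumption~\ref{asm} is in force from now on. Positive constants $c,C$ may depend on $\nu$, $Z$ and $(\sigma_k)$, and may change from line to line.

\subsection{Notation and standard estimates}

We decompose states as $x=v+z$ with $v=\Pi x$, $z=\Pi^\perp x$, and set $\rho(x)=\|z\|_{-1}$. Let $E\subset M_0$ be the span of $(g_k)_{k\in Z}$. Let $e_m$ be the complex exponential of frequency $m\in\Z^2\setminus\{0\}$ and let $q$ be the Fourier multiplier with symbol $q_m=1-N/|m|^2$, so that $Q(x)=\ip{qx}{x}$. Write $B_x=B(x,\cdot)$ and $B_k=B_{e_k}$. For $|k|^2=N$ one computes
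\begin{equation}\label{eq:Bk}
B_ke_m=c_{k,m}\,e_{m+k},\qquad c_{k,m}=(k\times m)\,q_m/N,
\end{equation}
where $k\times m=k_1m_2-k_2m_1$. For $v\in M_0$, the operator $B_v$ therefore vanishes on $M_0$ and satisfies $\ip{qy}{B_vy}=0$. It is a divergence-free transport operator plus an operator of order $-1$. Hence it generates a strongly continuous group on every Sobolev space, and $|\ip{y}{B_vy}|\le C\|v\|\|y\|^2$. We also use the classical bounds
\begin{equation}\label{eq:Bbounds}
\begin{gathered}
\|B(x,y)\|\le C\|x\|_1\|y\|_1,\qquad \|B(x,y)\|_{-1}\le C\|x\|_1\|y\|,\qquad \|\Pi B(x,y)\|\le C\|x\|\|y\|,\\
|\ip{y}{B(x,y)}|\le C\|x\|_1\|y\|^{3/2}\|y\|_1^{1/2}.
\end{gathered}
\end{equation}

To magnify a neighbourhood of $M_0$, set $S_r=\Pi+r\Pi^\perp$ and $T_r=r\Pi+\Pi^\perp$ for $r\ge0$, and consider
\begin{equation}\label{eq:NSr}
dX_t=F_r(X_t)\,dt+dW_t,\qquad F_r(x)=\nu\Delta x+T_r\Big(B_vz+\frac r2B(z,z)\Big).
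\end{equation}
For $r=1$ this is~\eqref{eq:NS}, and for $r=0$ it is the system of Definition~\ref{def:Lambda}. For every $r$, the process $S_rX_t$ solves~\eqref{eq:NS}. We denote the solution driven by a path $W=\omega$ by $\Phi^r_t(x,\omega)$ and the semigroup by $P^r_t$, and we omit $r$ when $r=1$. For $s>0$ and $u\in E$ one has
\begin{equation}\label{eq:scaling}
\Phi^r_t\circ S_s=S_s\circ\Phi_t^{rs},\qquad F_r(y+u)=F_r(y)-\nu Nu+T_rB_uy .
\end{equation}
Since the Euler nonlinearity conserves energy and enstrophy, solutions $X=v+z$ of~\eqref{eq:NSr} satisfy
\begin{gather}
\frac d{dt}\big(e^{2\nu Nt}Q(X_t)\big)=-2\nu e^{2\nu Nt}\|qX_t\|_1^2,\label{eq:Q}\\
\frac d{dt}\|z\|^2=-2\nu\|z\|_1^2+2\ip{z}{B_vz},\qquad \frac d{dt}\rho^2=-2\nu\|z\|^2+2\ip{(-\Delta)^{-1}z}{B_vz}.\label{eq:z}
\end{gather}
Note that $\|qx\|_1\ge c\|z\|_1$. Define
\[
\cC=\{Q<0\},\qquad \cC'=\{Q\le0\}\cap M_+,\qquad K_{L,\delta}=\{x\in\cC':\|x\|\le L,\ \rho(x)\ge\delta\}.
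\]
By~\eqref{eq:Q}, a solution started in $\cC'$ lies in $\cC$ at all positive times. On $\cC'$ one has $\rho\le\|z\|\le\sqrt N\rho$. The open set $\cC$ is connected, because $Q$ has at least four negative directions. The sets $K_{L,\delta}$ are weakly compact, because on bounded sets $Q$ is weakly lower semicontinuous and $\rho$ is weakly continuous.

The following facts are standard for $r=1$, see~\cite{HM06,KS12} and, for backward uniqueness, \cite{BT73}. The usual proofs apply to all $r\ge0$: the nonlinearity is quadratic, polynomial in $r$ and obeys the first line of~\eqref{eq:Bbounds}, and a priori bounds come from the equation for $S_rX$ and from~\eqref{eq:z}.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} For every continuous $E$-valued path $\omega$ with $\omega_0=0$, the solution is global, continuous in $M$ and locally square integrable in $H^1$. For $t>0$, $\Phi^r_t(x,\omega)-\omega_t$ is $C^1$ in time with values in every Sobolev space. By backward uniqueness for $z$, solutions started in $M_+$ stay in $M_+$.
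\item\label{S2} The map $(r,x,\omega)\mapsto\Phi^r_t(x,\omega)$ is $C^1$. Let $J_{s,t}$ be the propagator of the linearised equation. The derivative in the direction $\int_0^\cdot h$, for $h\in L^2([0,t],E)$, is $\cA_th=\int_0^tJ_{s,t}h_s\,ds$. If $t>0$, $r_j\to r$, and $x_j\to x$, $\xi_j\to\xi$ weakly, then the corresponding $\Phi_t$, $J_{0,t}\xi_j$ and $\cA_th$ converge in norm.
\item\label{S3} For $r=1$, the family $(X^x_t)_{t\ge1}$ is tight. Set $\Gamma=\sup_{t\le1}\|S_rX_t\|^2+\int_0^1\|S_rX_t\|_1^2\,dt$. There is $\eta_0>0$ such that, for all $r\ge0$ and $0<\eta\le\eta_0$,
\[
\E e^{\eta\|S_rX_t\|^2}\le \exp\big(C\eta+\eta e^{-\nu t}\|S_rx\|^2\big),\qquad \E e^{\eta\Gamma}\le Ce^{C\eta\|S_rx\|^2}.
\]
\end{enumerate}
By~\ref{S2} and Fatou's lemma, for $O\subset M$ open and $t>0$, the map $(r,x)\mapsto P^r_t(x,O)$ is weakly sequentially lower semicontinuous. If it is positive on a weakly compact set, it is therefore bounded below there. We call this \emph{uniform positivity}. For example, since $\|\Phi_t(x,0)\|\le e^{-\nu t}\|x\|$, for all $L,\epsilon>0$ there is an integer $n$ with
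\begin{equation}\label{eq:origin}
\inf_{\|x\|\le L}\Pb(\|X^x_n\|<\epsilon)>0 .
\end{equation}

We write $\Xi$ for any random variable of the form $\exp(C(1+\Gamma^{2/3}))$. By~\ref{S3},
\begin{equation}\label{eq:Xi}
\E\,\Xi\le C_\epsilon e^{\epsilon\|S_rx\|^2}\quad\text{for every }\epsilon>0 .
\end{equation}
At $x\in\cC'$, tangent vectors are measured in the norm
\[
\|\xi\|_{r,x}^2=\|S_r\xi\|^2+\|\Pi^\perp\xi\|^2/\rho(x)^2 .
\]

\begin{Lem}\label{lem:apriori}
For $r\ge0$, $x\in\cC'$ and $0\le s\le t\le1$, the solution of~\eqref{eq:NSr} satisfies
\[
\Big|\log\frac{\rho(X_t)}{\rho(x)}\Big|\le C(1+\Gamma^{1/2}),\qquad \int_0^1\|z_\tau\|_1^2\,d\tau\le\Xi\rho(x)^2,\qquad \|J_{s,t}\xi\|_{r,X_t}\le\Xi\|\xi\|_{r,X_s},
\]
with constants independent of $r$.
\end{Lem}

\begin{proof}
By~\eqref{eq:z}, $|\frac d{dt}\log\rho|\le C(1+\|v\|)$ on $\cC'$, and the first two bounds follow. Set $w=S_rX$ and $J_{s,t}\xi=a+b$ with $a\in M_0$, $b\in M_0^\perp$. Then $a+rb$ solves the linearisation of~\eqref{eq:NS} along $w$, and $\dot b=\nu\Delta b+\Pi^\perp(B_az+B(w,b))$. By~\eqref{eq:Bbounds} and Young's inequality,
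\[
\frac d{dt}\|a+rb\|^2\le C\|w\|_1^{4/3}\|a+rb\|^2,\qquad \frac d{dt}\|b\|^2\le C\|a\|^2\|z\|^2+C\|w\|_1^{4/3}\|b\|^2 .
\]
As $\|z\|^2\le N\rho^2$, the logarithmic derivative of $\|a+b\|_{r,X_t}^2$ is at most $C(1+\|w\|_1^{4/3})$.
\end{proof}

\subsection{Proof of the main result}

The proof rests on four lemmas, which are established in Sections~\ref{sec:algebra} and~\ref{sec:delayed}. Set $\cR_r=M$ for $r>0$ and $\cR_0=E\oplus M_0^\perp$.

\begin{Lem}\label{lem:range}
Let $r\ge0$, $x\in M_+$ and $t>0$. Almost surely, the closure of the range of $\cA_t$ is $\cR_r$.
\end{Lem}

\begin{Lem}\label{lem:support}
Let $r\ge0$, $x\in\cC'$ and $t>0$. The support of $\delta_xP^r_t$ contains every $y\in e^{-\nu Nt}\Pi x+\cR_r$ with $Q(y)\le Q(\Phi_t^r(x,0))$. In particular, for $r=1$ it contains $\{Q\le-N\|x\|^2\}$.
\end{Lem}

\begin{Lem}\label{lem:entry}
Let $x\in M_+$. Almost surely, the solution of~\eqref{eq:NS} satisfies $X_t^x\in\cC$ for all large $t$.
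\end{Lem}

Set $V(x)=e^{\eta\|x\|^2}$. Let $d_r$ be the Riemannian distance on $\cC$ associated with the norms $V(S_rx)\|\cdot\|_{r,x}$, and let $\mathrm{Lip}_r$ be the corresponding Lipschitz seminorm. The distance $d_r$ induces the norm topology on $\cC$, and $d_1(x,y)\ge\|x-y\|$.

\begin{Lem}\label{lem:gradient}
If $\eta\le\eta_0/8$ is small enough, there are $\gamma<1$ and $C$ such that, for all $r\ge0$, $n\ge1$ and bounded Lipschitz $f:(\cC,d_r)\to\mathbb R$,
\[
\mathrm{Lip}_r(P^r_nf)\le\gamma^n\,\mathrm{Lip}_r(f)+C\|f\|_\infty .
\]
\end{Lem}

We fix such an $\eta$. We also need the weak Harris theorem, in which $\mathcal W_{\sd}$ denotes the optimal transport cost for the cost function $\sd$.

\begin{Prop}[{\cite[Thm.~4.8]{HMS11}}]\label{prop:harris}
Let $P$ be a Markov kernel on a Polish space, $\sd\le1$ a continuous metric, and $U\ge0$ a continuous function with $PU\le\gamma'U+C$ for some $\gamma'<1$. Assume that for every $L$ and all sufficiently large $n$:
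\begin{enumerate}[label=(\alph*)]
\item $\mathcal W_{\sd}(\delta_xP^n,\delta_yP^n)\le\frac12\sd(x,y)$ whenever $\sd(x,y)<1$;
\item $\sup\{\mathcal W_{\sd}(\delta_xP^n,\delta_yP^n):U(x),U(y)\le L\}<1$.
\end{enumerate}
Then some power of $P$ is a strict contraction for $\mathcal W_{\tilde\sd}$, where $\tilde\sd(x,y)^2=\sd(x,y)(1+U(x)+U(y))$.
\end{Prop}

We apply it to metrics of the form $\sd=1\wedge C'd_r$ with $C'$ large. Lemma~\ref{lem:gradient} and Kantorovich duality then give (a), as well as $\mathcal W_{\sd}(\delta_xP,\delta_yP)\le C\sd(x,y)$. By Cauchy--Schwarz, the last bound also holds with $\tilde\sd$ in place of $\sd$. The conclusion thus implies that, whenever $|f(x)-f(y)|\le\tilde\sd(x,y)$ for all $x,y$,
\begin{equation}\label{eq:harris}
|P^nf(x)-P^nf(y)|\le Ce^{-cn}\tilde\sd(x,y),\qquad |P^{n+1}f(x)-P^nf(x)|\le Ce^{-cn}\sqrt{1+U(x)} .
\end{equation}
By the independent coupling, (b) holds as soon as $P^n(\cdot,O)$ is bounded below on $\{U\le L\}$ for some open $\sd$-ball $O$ of radius $1/4$.

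\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $P=P_1$. We prove five claims and then conclude.

\begin{Clm}\label{clm:corrector}
There are $\Lambda'\in\mathbb R$ and a continuous $\psi:\cC\to\mathbb R$, invariant under the maps $S_s$ for $s>0$, such that $|\psi(x)|\le C(1+\|\Pi x\|)$ and $G=\log\rho+\psi$ satisfies
\[
P^0_1G=G+\Lambda',\qquad |PG-G-\Lambda'|\le C\sqrt\rho\,V .
\]
\end{Clm}

\begin{proof}[Proof of Claim~\ref{clm:corrector}]
The maps $S_s$ are isometries of $d_0$ and commute with $\Phi^0_t$. Hence $P^0_1$ induces a kernel on the quotient, which we identify with $\Sigma=\{x\in\cC:\rho(x)=1\}$. We equip $\Sigma$ with $\bar d(x,y)=\inf_sd_0(x,S_sy)$. This is a continuous metric, since the normalisation $x\mapsto S_{1/\rho(x)}x$ is Lipschitz from $d_0$ to the norm. Lipschitz functions on $\Sigma$ are the same as scale-invariant $d_0$-Lipschitz functions, so Lemma~\ref{lem:gradient} holds on $\Sigma$.

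We apply Proposition~\ref{prop:harris} with $\sd=1\wedge C'\bar d$ and $U(x)=\|\Pi x\|^2$. Fix $z_*\in\Sigma\cap M_0^\perp$. By Lemma~\ref{lem:support}, the support of the law at time $n$ of the induced chain started at $x$ contains $e^{-\nu Nn}\Pi x+z_*$. For large $n$ this point is close to $z_*$, uniformly in $\|\Pi x\|\le L$. Uniform positivity on $\{x\in\cC':\rho(x)=1,\|\Pi x\|\le L\}$ gives (b).

Let $g=P_1^0\log\rho-\log\rho$. This function is scale invariant. By Lemma~\ref{lem:apriori} and~\eqref{eq:Xi}, it is $d_0$-Lipschitz and $|g(x)|\le C(1+\|\Pi x\|)$. Hence $|g(x)-g(y)|\le C\tilde\sd(x,y)$. By~\eqref{eq:harris}, $P^0_ng$ converges to a constant $\Lambda'$, and $\psi=\sum_{n\ge0}(P_n^0g-\Lambda')$ satisfies the stated bound, the identity $P^0_1G=G+\Lambda'$, and
\begin{equation}\label{eq:holder}
|\psi(x)-\psi(y)|\le C(1+\|\Pi x\|+\|\Pi y\|)\sqrt{d_0(x,y)} .
\end{equation}
By Lemma~\ref{lem:apriori}, for every $r\ge0$,
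\begin{equation}\label{eq:increment}
|G(X_1)-G(x)|\le C(1+\Gamma^{1/2}).
\end{equation}
This proves the last assertion when $\rho(x)\ge1$.

Now let $r=\rho(x)<1$ and $\bar x=S_r^{-1}x$. By~\eqref{eq:scaling},
\[
PG(x)-G(x)-\Lambda'=\E\big[G(\Phi_1^r(\bar x))-G(\Phi_1^0(\bar x))\big].
\]
The curve $s\mapsto\Phi^s_1(\bar x)$, $s\in[0,r]$, lies in $\cC$. Its derivative is $\int_0^1J_{t,1}(\partial_sF_s)(\Phi_t^s(\bar x))\,dt$, and $\|\partial_sF_s(v+z)\|\le C(\|v\|\|z\|+\|z\|_1^2)$. By Lemma~\ref{lem:apriori}, this derivative is at most $\Xi$ in the norm $\|\cdot\|_{s,\Phi^s_1(\bar x)}$, which dominates $\|\cdot\|_{0,\Phi^s_1(\bar x)}$. Using~\ref{S3} and~\eqref{eq:Xi} for each $s$, we obtain
\[
\E\, d_0\big(\Phi^r_1(\bar x),\Phi_1^0(\bar x)\big)\le CrV(x).
\]
Since $\log\rho$ is $1$-Lipschitz for $d_0$, \eqref{eq:holder} and Cauchy--Schwarz finish the proof.
\end{proof}

\begin{Clm}\label{clm:rate}
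One has $\Lambda'=\Lambda$. For $x\in\cC$, almost surely on the event that $\rho(X_n^x)\to0$ exponentially fast, one has $t^{-1}\log\rho(X^x_t)\to\Lambda$.
\end{Clm}

\begin{proof}[Proof of Claim~\ref{clm:rate}]
Let $r\in\{0,1\}$. By~\eqref{eq:increment} and~\ref{S3}, the martingale differences $G(X_{n+1})-P^r_1G(X_n)$ are bounded in $L^2$, so their partial sums are almost surely $o(n)$. By Borel--Cantelli, $\sup_{n\le t\le n+1}\|S_rX_t\|=o(n)$ and $V(S_rX_n)=O(n^2)$ almost surely. Claim~\ref{clm:corrector} then gives $t^{-1}\log\rho(X_t)\to\Lambda'$, almost surely if $r=0$ and almost surely on the stated event if $r=1$.

Let $M_-$ be the finite-dimensional span of the modes $|m|^2<N$, with projection $\Pi_-$. The case $r=0$, applied to a basis of $M_-$, shows that the norm of $\mathcal J_t|_{M_-}$ grows at rate $\Lambda'$. It remains to check that $\|\mathcal J_t\|\le C\|\mathcal J_t|_{M_-}\|$. As $\mathcal J_t$ preserves $\cC\cap M_0^\perp$, the map $\Pi_-\mathcal J_t$ is a bijection of $M_-$. Given $z\in M_0^\perp$ with $\Pi_-z=0$, choose $y\in M_-$ with $\Pi_-\mathcal J_t(z-y)=0$. Then $z-y\notin\cC$, so $\|y\|\le C\|z\|$. Hence $\|\Pi_-\mathcal J_t\|\le C\|\mathcal J_t|_{M_-}\|$. Finally, $\|\mathcal J_tz\|\le C\|\Pi_-\mathcal J_tz\|$ for all $z\in\cC\cap M_0^\perp$, and this set contains a ball of $M_0^\perp$.
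\end{proof}

For the rest of the proof, $X$ denotes the solution of~\eqref{eq:NS}.

\begin{Clm}\label{clm:drift}
Let $\Lambda\ne0$. There are $\theta\in(0,\frac12]$, $\kappa\in(0,\eta]$, $\gamma'<1$ and $L,\delta>0$ such that, on $\cC$,
\[
U(x)=\exp\big(\theta(-\operatorname{sign}(\Lambda)G(x)+\kappa\|x\|^2)\big)\quad\text{satisfies}\quad PU\le\gamma'U+C1_{K_{L,\delta}} .
\]
\end{Clm}

\begin{proof}[Proof of Claim~\ref{clm:drift}]
One has $PU/U=\E e^{\theta Y}$, where
\[
Y=-\operatorname{sign}(\Lambda)(G(X_1)-G(x))+\kappa(\|X_1\|^2-\|x\|^2).
\]
Since $\E\|X_1\|^2\le\|x\|^2+C$, we can fix $\kappa$ so that $\E Y\le-|\Lambda|/2+C\sqrt\rho\,V$. By~\eqref{eq:increment}, \ref{S3} and~\eqref{eq:Xi}, $\E e^Y\le Ce^{-c\|x\|^2}$. For $L$ large, Jensen's inequality thus gives $\E e^{\theta Y}\le e^{-\theta}$ on $\{\|x\|>L\}$. On $\{\|x\|\le L\}$, the quantity $\E e^{|Y|}$ is bounded. If moreover $\rho<\delta$ with $\delta$ small, then $\E e^{\theta Y}\le1-\theta|\Lambda|/4+C\theta^2$. We take $\theta$ small and note that $PU$ is bounded on $K_{L,\delta}\cap\cC$.
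\end{proof}

\begin{Clm}\label{clm:null}
Let $\Lambda=0$. Then $P$ has no invariant distribution on $\cC$, and $\limsup_n\rho(X^x_n)>0$ almost surely for all $x\in\cC$.
\end{Clm}

\begin{proof}[Proof of Claim~\ref{clm:null}]
Set $U_1=e^{G/4}$ and $U_2=\sqrt\rho\,V^2$. Then $U_1\le C\min(V,\sqrt{U_2})$ and $(1+U_1)|PG-G|\le CU_2$. By Lemma~\ref{lem:apriori}, \ref{S3} and~\eqref{eq:Xi}, there is $L$ such that
\[
PU_2\le\tfrac12U_2+C\sqrt\rho\,1_{\{\|x\|\le L\}} .
\]
We next show that $\Pb(G(X_1)-G(x)\ge1)$ is bounded below on $\cC\cap\{\|x\|\le L\}$. Let $O=\{y\in\cC:\|\Pi y\|<L+1,\ \rho(y)>L'\}$. By Lemma~\ref{lem:support} and uniform positivity, $P_1^r(\bar x,O)$ is bounded below on
\[
\{(r,\bar x):r\ge0,\ \bar x\in\cC',\ \rho(\bar x)=1,\ \|S_r\bar x\|\le L\}.
\]
For $L'$ large, the assertion follows from~\eqref{eq:scaling} and the bound on $\psi$. The strict convexity of the exponential now gives
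\[
PU_1-U_1\ge-CU_2+c\rho^{1/4}1_{\{\|x\|\le L\}} .
\]
Put $\Psi_\pm=-G\pm(U_1-\alpha U_2)$. Choosing first $\alpha\ge2$ large and then $\delta$ small, we get
\[
P\Psi_+>\Psi_+\quad\text{and}\quad P\Psi_-<\Psi_-\quad\text{on }\cC\setminus K_{L,\delta}.
\]

Let $a$ be an upper bound for $\Psi_+$ on $K_{L,\delta}\cap\cC$ and let $\phi=\max(\Psi_+-a,0)$. Then $P\phi\ge\phi$, with strict inequality where $\phi>0$. Suppose that $\mu$ is a $P$-invariant distribution on $\cC$. By~\ref{S3}, $\mu(V^3)<\infty$. Together with~\eqref{eq:increment}, this shows that $\phi(X_1)-\phi(X_0)$ is integrable when $X_0$ has law $\mu$. Its mean is zero, as one sees by truncating $\phi$. Hence $\mu(\phi>0)=0$. But $\phi(x)\to+\infty$ as $x\to0$ in $\cC$, and $\mu$ charges every neighbourhood of $0$ by~\eqref{eq:origin}. This is a contradiction.

From $U_2\ge\log U_2$ we get $\Psi_-(x)\ge-\frac12\log\rho(x)+\eta\|x\|^2-C$, which is bounded below. By supermartingale convergence, $\Psi_-(X_n)$ converges almost surely on the event that $K_{L,\delta}$ is visited finitely often, so $\rho(X_n)$ stays away from $0$ on that event. On its complement, $\limsup_n\rho(X_n)\ge\delta$.
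\end{proof}

\begin{Clm}\label{clm:proba}
Let $\Lambda=0$ and $x\in\cC$. Then $\rho(X^x_t)\to0$ in probability.
\end{Clm}

\begin{proof}[Proof of Claim~\ref{clm:proba}]
We adapt the proof of the renewal theorem in~\cite{EFP49}. Let $L,\delta>0$ be arbitrary with $K_{L,\delta}\neq\emptyset$, and let $f:M\to[0,1]$ be Lipschitz and vanish outside $\{\|y\|\le L,\rho(y)\ge\delta\}$. Set $\ell=\limsup_n\sup_{K_{L,\delta}}P_nf$. Conditioning on the first visit of $(X_n)$ to $K_{L,\delta}$ shows that
\begin{equation}\label{eq:limsup}
\limsup_nP_nf\le\ell\quad\text{on }\cC .
\end{equation}
Choose $n_j\to\infty$ and $x_j\to x_\infty$ weakly in $K_{L,\delta}$ with $P_{n_j}f(x_j)\to\ell$. By Lemma~\ref{lem:gradient}, the functions $P_nf$ are equicontinuous on $\cC$. With~\ref{S2}, this yields $P_{n_j}f(x_\infty)\to\ell$. In view of~\eqref{eq:limsup}, it follows that $P_{n_j-k}f\to\ell$ in $L^1(\delta_{x_\infty}P_k)$ for every $k\ge1$.

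Fix $x_*$ with $Q(x_*)\le-NL^2$. By Lemma~\ref{lem:support}, $x_*$ lies in the support of every $\delta_{x_\infty}P_k$, so equicontinuity gives $P_{n_j-k}f(x_*)\to\ell$ for all $k\ge1$. Let $k_j\to\infty$ slowly enough. The measures $k_j^{-1}\sum_{k=1}^{k_j}\delta_{x_*}P_{n_j-k}$ are tight, and any limit point $\mu$ is $P$-invariant, carried by $\{Q\le0\}$, and satisfies $\mu(f)=\ell$. The restriction of $\mu$ to $\cC'$ is invariant and carried by $\cC$, so it vanishes by Claim~\ref{clm:null}. Thus $\ell=0$.

Since $\|X_n^x\|$ is bounded in probability, \eqref{eq:limsup} now gives $\rho(X^x_n)\to0$ in probability. Lemma~\ref{lem:apriori} extends this to real times.
\end{proof}

We can now conclude. By Lemma~\ref{lem:entry} and the Markov property, it suffices to consider $x\in\cC$. Recall that $\rho$ is comparable to $d(\cdot,M_0)$ on $\cC$.

\emph{Assertions (i) and (ii).} Let $\Lambda<0$, let $U$ and $K_{L,\delta}$ be as in Claim~\ref{clm:drift}, and let $\tau$ be the first visit of $(X_n)$ to $K_{L,\delta}$. One has $U\ge c\rho^\theta$, and $U(y)\to0$ as $y\to0$. Since $U(X_{n\wedge\tau})$ is a supermartingale, $\Pb(\tau=\infty)\ge1/2$ for initial states near $0$. By~\eqref{eq:origin}, the probability of finitely many visits to $K_{L,\delta}$ is then bounded below on $K_{L,\delta}$. By L\'evy's zero--one law, there are almost surely finitely many visits. Moreover, $\E[U(X_n);\tau>n]\le(\gamma')^nU(x)$. Applying this from each integer time shows that $\rho(X_n)\to0$ exponentially fast almost surely, and Claim~\ref{clm:rate} gives the rate. The almost sure statement in (ii) is part of Claim~\ref{clm:null}.

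With Claim~\ref{clm:proba}, we thus have $d(X_t,M_0)\to0$ in probability whenever $\Lambda\le0$. We finish with a variant of~\cite[Thm.~1]{BHT26}. The set $\mathcal L$ of limit points of $\delta_xP_t$ is tight and its elements are carried by $M_0$. By tightness and the Feller property, $\mathcal L\subset\mathcal LP_s$ for all $s$. The Ornstein--Uhlenbeck process converges to $\mu_0$ uniformly over tight families of initial laws, so $\mathcal L=\{\mu_0\}$.

\emph{Assertion (iii).} Let $\Lambda>0$. The function $U$ of Claim~\ref{clm:drift} satisfies
\[
c\rho^{-\theta}e^{\theta\kappa\|x\|^2/2}\le U\le C\rho^{-\theta}V,
\]
so each of its sublevel sets is contained in some $K_{L,\delta}$. We apply Proposition~\ref{prop:harris} on $\cC$ with $\sd=1\wedge C'd_1$. Condition (b) follows from Lemma~\ref{lem:support} and uniform positivity, using a ball centred at a point with $Q\le-NL^2$. By~\eqref{eq:harris}, $\delta_xP_n$ is Cauchy for $d_{\mathrm{FM}}$, its limit $\mu_+$ does not depend on $x\in\cC$, and
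\[
d_{\mathrm{FM}}(\delta_xP_n,\mu_+)\le Ce^{-cn}\sqrt{1+U(x)} .
\]
As $P_s(1+U)\le C\rho^{-\theta}V^2$ for $s\in[0,1]$, the stated rate follows with $p=\theta/2$. By the Feller property, $\mu_+$ is invariant. It is carried by the closed set $\{Q\le0\}$, and $\mu_+(\rho^{-\theta})<\infty$ because $\sup_nP_nU(x)<\infty$. Hence $\mu_+(\cC')=1$, and then $\mu_+(\cC)=1$ by invariance. Uniqueness follows from convergence for all $x\in M_+$.

Finally, by~\eqref{eq:origin}, the support of $\mu_+$ contains points of $\cC$ of arbitrarily small norm. By Lemma~\ref{lem:support} it contains $\cC$, whose closure is $\{Q\le0\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If two elements of $Z$ have different lengths, uniqueness and convergence are proved in~\cite{HM06,HM08}. If all have length $1$, then $Q\ge\frac12\|z\|^2$ and~\eqref{eq:Q} gives $d(X_t,M_0)\to0$, as noted in~\cite[Rem.~3.4]{HS26}. Convergence to $\mu_0$ follows as above. The remaining case is Theorem~\ref{thm:main}.
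\end{proof}

\subsection{The Lie algebra of the forced modes}\label{sec:algebra}

Let $\mathfrak g$ be the Lie algebra of operators on smooth mean-zero functions generated by $\{B_u:u\in E\}$.

\begin{Lem}\label{lem:algebra}
\begin{enumerate}[label=(\roman*)]
\item If $x\in M_+$ is smooth and $\zeta\in M$ is orthogonal to $\mathfrak gx$, then $\zeta$ is a multiple of $qx$.
\item The orbit of any $x\in\cC$ under the group generated by $\{e^{B_u}:u\in E\}$ is dense in $\{Q=Q(x)\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We complexify and extend the scalar product bilinearly. For trigonometric polynomials $y,y'$, define the operator
\[
y\wedge y':\ x\mapsto\ip{qy'}{x}\,y-\ip{qy}{x}\,y' .
\]
These operators span a Lie algebra $\mathfrak o$. If $R$ is one of the $B_k$ or an element of $\mathfrak o$, then $[R,y\wedge y']=Ry\wedge y'+y\wedge Ry'$.

The set $Z$ contains three pairwise non-parallel vectors. Otherwise $Z=\{\pm k,\pm l\}$ with $|k\times l|=1$, so that $N^2=(k\cdot l)^2+1$ and $N=1$.

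\emph{Step 1: a compact diagonal operator.} By~\eqref{eq:Bk}, $[B_k,B_{-k}]$ is diagonal, and its eigenvalue at $e_m$ is
\[
\frac{4\,(k\times m)^2(k\cdot m)\,q_m}{N\,|m+k|^2\,|m-k|^2},
\]
understood as $0$ for $m=\pm k$. If $|m|^2\ne N$, this is non-zero for any $k\in Z$ that is neither parallel nor orthogonal to $m$, and such a $k$ exists. We can thus fix a real linear combination $D$ of the $[B_k,B_{-k}]$, $k\in Z$, whose eigenvalues $\lambda(m)$ are non-zero whenever $|m|^2\ne N$. The function $\lambda$ is odd, rational outside $Z$, and $O(|m|^{-1})$. One has
\[
[D,e_a\wedge e_b]=(\lambda(a)+\lambda(b))\,e_a\wedge e_b ,
\]
and we call $\lambda(a)+\lambda(b)$ the weight of $e_a\wedge e_b$. Since $\lambda$ is non-zero and vanishes at infinity,
\begin{equation}\label{eq:nonconstant}
\text{for }h\ne0,\text{ the rational function }a\mapsto\lambda(a+h)-\lambda(a)\text{ is not constant.}
\end{equation}

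\emph{Step 2: a finite-rank operator.} Fix $k_0\in Z$. By~\eqref{eq:Bk}, on trigonometric polynomials,
\[
B_{k_0}=\frac1{2N}\sum_{m:\,k_0\times m\ne0}(k_0\times m)\,e_{m+k_0}\wedge e_{-m},
\]
where the terms indexed by $m$ and $-m-k_0$ are equal. The weights $\lambda(m+k_0)-\lambda(m)$ of these terms are $O(|m|^{-2})$, and infinitely many are non-zero by~\eqref{eq:nonconstant}. Choose a non-zero weight $w$ so small that the terms of weight $w$ involve only frequencies of length greater than $\sqrt N$. There are finitely many such terms, and their sum is a non-zero element $A\in\mathfrak o$.

The operator $[D,B_{k_0}]$ is a weighted shift with coefficients $O(|m|^{-1})$, so it is compact. The point $w$ is isolated in the bounded set of weights. We can therefore choose polynomials $p_n$ converging to $w^{-1}1_{\{w\}}$ uniformly on this set, and then
\begin{equation}\label{eq:Alimit}
p_n(\ad D)[D,B_{k_0}]\to A\quad\text{in operator norm on every Sobolev space.}
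\end{equation}

Let $\mathfrak f\subset\mathfrak o$ be any complex subalgebra that contains $A$ and is stable under complex conjugation and under $\ad B_k$ for $k\in Z$. In Steps 3 and 4 we show that $\mathfrak f=\mathfrak o$. Being stable under $\ad D$, the algebra $\mathfrak f$ contains the weight components of each of its elements.

\emph{Step 3: elementary operators.} Let $a_0$ be a frequency of maximal length occurring in $A$. It occurs only through a non-zero multiple of $e_{a_0}\wedge e_{b_0}$, where $b_0=k_0-a_0$. Every other frequency $m$ in $A$ satisfies $a_0\cdot m<|a_0|^2$. Choose non-parallel $k,l\in Z$ with $k\cdot a_0>0$, $l\cdot a_0>0$ and $k\times a_0\ne0$. We say that a property holds for \emph{generic} $a$ if it holds for all $a\in a_0+\mathbb Nk+\mathbb Nl$ outside the zero set of some non-zero polynomial. Finitely many such properties can always be satisfied simultaneously, and ``$|a|$ is large'' is one of them.

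For $a=a_0+ik+jl$, expand $(\ad B_l)^j(\ad B_k)^iA\in\mathfrak f$ by the Leibniz rule. The result is a combination of terms $e_{a'}\wedge e_{b'}$ with $a'+b'=a+b_0$. Taking scalar products with $a_0$ shows that the frequency $a$ arises only when all $i+j$ shifts are applied to $a_0$. The frequencies along this path have length at least $|a_0|>\sqrt N$. By~\eqref{eq:Bk}, the coefficient of $e_a\wedge e_{b_0}$ is therefore non-zero provided $l\times a\neq0$.

Suppose that another term $e_{a'}\wedge e_{b'}$, with $|a'|\ge|b'|$, has the same weight as $e_a\wedge e_{b_0}$. If $|a|$ is large then so is $|a'|$, and hence $|\lambda(b')|\ge|\lambda(b_0)|/2>0$. Thus $b'\ne b_0$ belongs to a fixed finite set and
\[
\lambda(a+b_0-b')-\lambda(a)=\lambda(b_0)-\lambda(b') .
\]
By~\eqref{eq:nonconstant}, this is impossible for generic $a$. Hence $e_a\wedge e_{b_0}\in\mathfrak f$ for generic $a$.

\emph{Step 4: propagation.} Call $b$ \emph{good} if $e_a\wedge e_b\in\mathfrak f$ for generic $a$. For any $k\in Z$,
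\[
[B_k,e_a\wedge e_b]=c_{k,a}\,e_{a+k}\wedge e_b+c_{k,b}\,e_a\wedge e_{b+k},
\]
and by~\eqref{eq:nonconstant} the two terms have different weights for generic $a$. Goodness therefore propagates along every step $b\to b+k$ with $|b|^2\ne N$ and $k\times b\ne0$. We call these steps allowed.

Every $b\ne0$ can be reached from $b_0$ by allowed steps. To see this, choose $k\in Z$ with $k\times b\ne0$ and $k\cdot b\ge0$. Then $|b+nk|^2>N$ for $n\ge1$, so $b$ can be reached from points arbitrarily far from the origin. In the same way, such points can be reached from $b_0$. Since $Z$ generates $\Z^2$, any two points far from the origin are joined by a path with steps in $Z$ that stays far from the origin. A step $m\to m+k$ of this path with $k\times m=0$ can be replaced by the allowed steps $m\to m+l\to m+l+k\to m+k$, where $l\in Z$ is not parallel to $k$.

Hence every $b$ is good. Given $b,b'$ and generic $a$, the algebra $\mathfrak f$ contains $e_a\wedge e_b$ and the conjugate $e_{-a}\wedge e_{b'}$ of $e_a\wedge e_{-b'}$. So it contains
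\[
[e_a\wedge e_b,\,e_{-a}\wedge e_{b'}]=-q_a\,e_b\wedge e_{b'}+1_{\{b'=-b\}}\,q_b\,e_{-a}\wedge e_a .
\]
Subtracting the same expression with $b$ and $b'$ exchanged gives $e_b\wedge e_{b'}\in\mathfrak f$. Thus $\mathfrak f=\mathfrak o$.

\emph{Step 5: proof of (i).} Take the closure of the complexification of $\mathfrak g$, for pointwise convergence, among continuous operators on smooth functions. It is a Lie algebra because the bracket is separately continuous. It is stable under conjugation and contains $A$ by~\eqref{eq:Alimit}, so it contains $\mathfrak o$. Hence $\ip{qy'}{x}\ip{\zeta}{y}=\ip{qy}{x}\ip{\zeta}{y'}$ for all $y,y'$. As $qx\ne0$, this proves (i).

\emph{Step 6: proof of (ii).} Let $\mathcal G$ be the norm closure in $\mathrm{GL}(M)$ of the group in (ii). Let $\mathfrak l$ be the set of bounded real operators $R$ with $e^{sR}\in\mathcal G$ for all $s\in\mathbb R$. By the Trotter formulas, $\mathfrak l$ is a norm-closed Lie algebra. It is stable under conjugation by $\mathcal G$, and it contains the one-sided norm derivative at $0$ of any curve in $\mathcal G$ issued from the identity, when this derivative exists.

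If $R$ is compact, then $s\mapsto e^{-sB_u}Re^{sB_u}$ is norm continuous, since the group and its adjoint are strongly continuous. Let $u,u'$ be the cosine and sine of frequency $k\in Z$. Then $R=[B_u,B_{u'}]=\frac i2[B_k,B_{-k}]$ is compact, and
\[
e^{-sB_{u'}}B_ue^{sB_{u'}}-B_u=\int_0^se^{-\sigma B_{u'}}Re^{\sigma B_{u'}}\,d\sigma=sR+o(s)
\]
in operator norm. Duhamel's formula gives $e^{-sB_u}e^{-sB_{u'}}e^{sB_u}e^{sB_{u'}}=1+s^2R+o(s^2)$. Hence $R\in\mathfrak l$, and so $iD\in\mathfrak l$. Next, if $R=iD$ or $R\in\mathfrak l\cap\mathfrak o$, then $[R,B_u]$ is compact for all $u\in E$. It is thus the norm derivative of $e^{-sB_u}Re^{sB_u}$ at $0$ and belongs to $\mathfrak l$. By~\eqref{eq:Alimit} and Steps 3 and 4, the complexification of $\mathfrak l$ contains $\mathfrak o$.

Let $M^n$ be the span of the modes $|m|\le n$, with $n$ large. The exponentials of the real operators $y\wedge y'$ with $y,y'\in M^n$ belong to $\mathcal G$ and act trivially on $(M^n)^\perp$. They generate the identity component of the orthogonal group of $Q$ on $M^n\cap M_0^\perp$, as well as the shears $x\mapsto x+\ip{qy}{x}v$ with $v\in M_0$. Since $Q$ has at least two negative directions, they act transitively on each negative level set of $Q$ in $M^n$. Now let $Q(x)=Q(y)<0$ and let $x^n,y^n$ be the projections onto $M^n$. For large $n$, an element of $\mathcal G$ maps $x$ to $\sqrt{Q(x^n)/Q(y^n)}\,y^n+(x-x^n)$, and this tends to $y$.
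\end{proof}

\subsection{Proofs of the four lemmas}\label{sec:delayed}

\begin{proof}[Proof of Lemma~\ref{lem:range}]
By~\eqref{eq:scaling} we may assume $r\in\{0,1\}$. We work on the almost sure event that the quadratic covariations of the $\beta^k$ along dyadic partitions take their usual values on every interval. On this event the following holds for all $C^1$ functions $f_0,f_k$, adapted or not: if $f_0+\sum_kf_k\beta^k$ vanishes on an interval, then so do all the $f_k$. Indeed, its quadratic variation is $\int\sum_k|f_k|^2$.

The range of $\cA_t$ is clearly contained in $\cR_r$. Let $\zeta$ be orthogonal to it and set $\zeta_s=J_{s,t}^*\zeta$. Then $\zeta_s\perp E$ and $\dot\zeta_s=-DF_r(X_s)^*\zeta_s$. By parabolic regularity, $\zeta_s$ and $Y_s=X_s-W_s$ are $C^1$ on $(0,t)$ with values in every Sobolev space. Differentiating $\ip{\zeta_s}{u}=0$ and using~\eqref{eq:scaling} gives $\ip{\zeta_s}{T_rB_uY_s}=0$ for all $u\in E$.

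Suppose that $\ip{\zeta_s}{T_rRY_s}=0$ on $(0,t)$ for some $R\in\mathfrak g$. Elements of $\mathfrak g$ vanish on $M_0$, so $RT_r=R$. Differentiating and using~\eqref{eq:scaling} again,
\[
0=\ip{\zeta_s}{T_rRF_r(Y_s)-DF_r(Y_s)T_rRY_s}+\ip{\zeta_s}{T_r[R,B_{W_s}]Y_s}.
\]
The coefficients of the $\beta^k$ must vanish, so $\ip{\zeta_s}{T_r[R,B_u]Y_s}=0$ for all $u\in E$. By induction, $T_r\zeta_s\perp\mathfrak gY_s=\mathfrak gX_s$. As $X_s\in M_+$, Lemma~\ref{lem:algebra}(i) gives $T_r\zeta_s=\alpha_s\,qX_s$ for some $C^1$ function $\alpha$.

It remains to exclude this direction, which we do using the viscosity. Differentiating the identity $\ip{qy}{F_r(y)}=\nu\ip{qy}{\Delta y}$ in $y$ gives $qF_r(y)+DF_r(y)^*qy=2\nu\Delta qy$. Also, $DF_0(y)^*$ preserves $M_0$. Applying $\Pi^\perp$ to the equation for $\zeta_s$ therefore yields
\[
\dot\alpha_s\,qX_s+2\nu\alpha_s\,\Delta qX_s=0 .
\]
Suppose that $\alpha\ne0$ on an interval. There, $z_s$ is an eigenfunction of $-\Delta$, whose eigenvalue $N'\ne N$ is constant by continuity. For $|m|^2\notin\{N,N'\}$, we differentiate $\ip{X_s}{e_m}=0$ and extract the coefficients of the $\beta^k$. This gives $\ip{B_kz_s}{e_m}=0$ for all $k\in Z$. Now pick a frequency $m'$ of $z_s$ and $k\in Z$ with $k\times m'\ne0$ and $k\cdot m'\ge0$. By~\eqref{eq:Bk}, $B_kz_s$ has a non-zero coefficient at $m'+k$, while $|m'+k|^2\ge N+N'$. This is a contradiction.

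Hence $\alpha=0$. Letting $s\to t$ gives $T_r\zeta=0$ and $\zeta\perp E$, that is, $\zeta\perp\cR_r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:support}]
Again we may assume $r\in\{0,1\}$. By~\ref{S2}, the support $\mathcal S_t$ of $\delta_xP_t^r$ is the closure of the set of all $\Phi^r_t(x,\omega)$. It is connected and contained in the affine space $\mathcal E_t=e^{-\nu Nt}\Pi x+\cR_r$.

We first show that $\mathcal S_t$ is stable under $y\mapsto e^{T_rB_u}y+u'$ for all $u,u'\in E$. It suffices to treat $y=\Phi^r_t(x,\omega)$. Take $\phi\in C_c^\infty(0,1)$ with integral $1$ and a small $\tau>0$. On $[t-\tau,t]$, use the rescaled time $\sigma=(s-t+\tau)/\tau$ and put $p_s=\tau^{-1}\phi(\sigma)u+\sigma u'$. Keep $\omega$ on $[0,t-\tau]$ and continue it by $\dot\omega=\dot p+\nu Np$. By~\eqref{eq:scaling}, $Y=X-p$ solves
\[
\partial_\sigma Y=\phi(\sigma)T_rB_uY+\tau\big(F_r(Y)+\sigma T_rB_{u'}Y\big).
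\]
As $\tau\to0$, its initial value tends to the smooth function $y$. Let $\bar Y$ be the smooth solution of this equation with $\tau=0$ and initial value $y$. The energy estimate gives $\partial_\sigma\|Y-\bar Y\|^2\le C\|Y-\bar Y\|^2+C\tau$. Here we use that the cubic term cancels when $r=1$, and that $\Pi Y$ is bounded when $r=0$. Hence $X_t\to e^{T_rB_u}y+u'$, as required.

For $r=0$, we have $e^{T_0B_u}=\Pi+\Pi^\perp e^{B_u}$, and $R\mapsto\Pi+\Pi^\perp R$ is multiplicative on operators that fix $M_0$ pointwise. So for both values of $r$, Lemma~\ref{lem:algebra}(ii) shows that if $y\in\mathcal S_t\cap\cC$, then $\mathcal S_t$ contains $\mathcal E_t\cap\{Q=Q(y)\}$. As $Q(\mathcal S_t)$ is an interval, it remains to prove that it is unbounded below.

Let $m(t)=e^{2\nu Nt}\inf_{\mathcal S_t}Q\in[-\infty,0)$. By~\eqref{eq:Q}, $m$ is non-increasing. Suppose that $m(t)$ is finite. Being closed, $\mathcal S_t$ then contains every $y\in\mathcal E_t$ with $e^{2\nu Nt}Q(y)=m(t)$. Since $\Phi^r_s(y,0)\in\mathcal S_{t+s}$, \eqref{eq:Q} gives, for every smooth such $y$,
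\[
\limsup_{s\downarrow0}\frac{m(t+s)-m(t)}s\le-2\nu\|qy\|_1^2 .
\]
The right-hand side is unbounded below on this level set. So the right derivative of $m$ is $-\infty$ wherever $m$ is finite. But if $m(t)$ were finite, $m$ would be finite and monotone on $(0,t]$, and hence differentiable almost everywhere there. Thus $m(t)=-\infty$.

The last assertion follows from $Q(\Phi_t(x,0))\ge-N\|\Phi_t(x,0)\|^2\ge-N\|x\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entry}]
Let $\Omega_L$ be the set of paths $\omega$ such that $\|\omega_t\|\le L(1+t)$ and $Q(\Phi_t(x,\omega))\ge0$ for all $t\ge0$. We must show that $\Pb(\Omega_L)=0$ for every $L$. Constants may now depend on $x$ and $L$, but not on $\omega\in\Omega_L$. On $\Omega_L$, \eqref{eq:Q} gives
\begin{equation}\label{eq:fast}
\int_0^\infty e^{2\nu Nt}\|z_t\|_1^2\,dt\le C .
\end{equation}
The drift of $v$ is $-\nu Nv+O(\|v\|\|z\|+\|z\|^2)$, so Gronwall's lemma gives $\|v_t\|\le C(1+t)$. Integrating the first identity in~\eqref{eq:z} over $[t,\infty)$ then gives $\|z_t\|^2\le C(1+t)e^{-2\nu Nt}$.

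Let $\omega,\omega'\in\Omega_L$ have the same increments after a time $t_0$, and let $X,X'$ be the corresponding solutions. Decompose along $M_0\oplus M_0^\perp$
\[
e^{\nu N(t-t_0)}(X'_t-X_t)=a_t+b_t,\qquad \tfrac12(X_t+X_t')=\bar v_t+\bar z_t .
\]
For $t\ge t_0$ one has $\frac d{dt}(a+b)=\nu(\Delta+N)b+B(\bar v+\bar z,a+b)$. Recall that $B_{\bar v}a=0$ and $\ip{qb}{B_{\bar v}b}=0$. For $t_0$ large, \eqref{eq:Bbounds} thus yields
\[
\frac d{dt}Q(b)\le-c\|b\|_1^2+C\|\bar z\|^2\|a\|^2,\qquad \|\dot a\|\le C(1+t)\|b\|+C\|\bar z\|\|a\| .
\]
By~\eqref{eq:fast}, $I=\int_{t_0}^\infty\|b_t\|_1^2\,dt$ is finite, so $Q(b_t)\to0$ along a sequence of times. The second inequality gives $\|a_t\|^2\le C(\|a_{t_0}\|^2+(1+t)^3I)$. Integrating the first, we obtain
\[
cI\le Q(b_{t_0})+\epsilon(t_0)\big(\|a_{t_0}\|^2+I\big),
\]
where $\epsilon(t_0)\to0$ as $t_0\to\infty$. Fix a deterministic $t_0$ with $\epsilon(t_0)\le\min(c,1)$. For all such pairs $\omega,\omega'$, we then have
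\begin{equation}\label{eq:thin}
Q(X'_{t_0}-X_{t_0})+\|\Pi(X'_{t_0}-X_{t_0})\|^2\ge0 .
\end{equation}

Let $h\in L^2([0,t_0],E)$ be non-zero and set $\hat h_t=\int_0^{t\wedge t_0}h_s\,ds$. The law of $W$ disintegrates into non-degenerate Gaussian measures on the lines parallel to $\hat h$, and a subset of a line has at most countably many isolated points. So for almost every $\omega\in\Omega_L$, there are non-zero $s_n\to0$ with $\omega+s_n\hat h\in\Omega_L$. Dividing~\eqref{eq:thin} by $s_n^2$ gives
\[
Q(\cA_{t_0}h)+\|\Pi\cA_{t_0}h\|^2\ge0 .
\]
Almost surely on $\Omega_L$, this holds for a countable dense set of $h$. If $\Pb(\Omega_L)>0$, Lemma~\ref{lem:range} would give $Q(y)+\|\Pi y\|^2\ge0$ for all $y\in M$. This is false for a mode of length $1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gradient}]
Call $h$ \emph{elementary} if it is a finite sum of terms $\chi h'$, where $h'\in L^2([0,1],E)$ is deterministic and $\chi$ is a smooth function of finitely many Wiener integrals on $[0,1]$, bounded together with its derivatives. Gaussian integration by parts gives a constant $C(h)$, depending only on $h$, such that
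\begin{equation}\label{eq:ibp}
\big|\E[Df(X_1)\cA_1h]\big|\le C(h)\|f\|_\infty
\end{equation}
for all bounded, $d_r$-Lipschitz $f\in C^1(\cC)$. The left-hand side is well defined by Lemma~\ref{lem:apriori} and~\ref{S3}.

We claim that there are $\gamma<1$ and a \emph{finite} set $\mathcal H$ of elementary controls with the following property. For all $r\ge0$, $x\in\cC'$ and $\|\xi\|_{r,x}\le1$, some $h\in\mathcal H$ satisfies
\begin{equation}\label{eq:control}
\E\big[V(S_rX_1)\|J_{0,1}\xi-\cA_1h\|_{r,X_1}\big]\le\gamma V(S_rx).
\end{equation}
By~\eqref{eq:scaling} and the identity $\|S_s\xi\|_{r,S_sy}=\|\xi\|_{rs,y}$, we may assume $\rho(x)=1$. Set
\[
\Theta_h(r,x,\xi)=\big(\E\|J_{0,1}\xi-\cA_1h\|^2_{r,X_1}\big)^{1/2}.
\]
By~\ref{S3}, the left-hand side of~\eqref{eq:control} is at most $e^{C\eta}V(S_rx)^{e^{-\nu}}\Theta_h$. Fix $\gamma_0\in(e^{-\nu N},1)$ and take $\eta$ so small that $\gamma=e^{C\eta}\gamma_0<1$. By Lemma~\ref{lem:apriori} and~\eqref{eq:Xi}, there is $L$ such that $h=0$ satisfies~\eqref{eq:control} whenever $\|S_rx\|>L$.

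The remaining triples form the set
\[
\{(r,x,\xi):r\ge0,\ x\in\cC',\ \rho(x)=1,\ \|S_rx\|\le L,\ \|\xi\|_{r,x}\le1\},
\]
which is compact and metrisable for the weak topology. Each $\Theta_h$ is continuous on it, by~\ref{S2} and the uniform integrability provided by Lemma~\ref{lem:apriori}. It therefore suffices to find, for each fixed triple, an elementary $h$ with $\Theta_h<\gamma_0$.

Consider the Hilbert space of $\cR_r$-valued functions $Y$ of $(W_t)_{t\le1}$, with squared norm $\E\|Y\|^2_{r,X_1}$. If $Y$ is orthogonal to $\cA_1h$ for all elementary $h$, then $\ip{Y}{\cA_1h'}_{r,X_1}=0$ almost surely for each deterministic $h'$. Taking a countable dense set of $h'$, Lemma~\ref{lem:range} gives $Y=0$. So the $\cA_1h$ are dense in this space. If $r>0$, it follows that $\inf_h\Theta_h=0$. If $r=0$, we approximate $\Pi^\perp J_{0,1}\xi$ and use $\Pi J_{0,1}\xi=e^{-\nu N}\Pi\xi$ to get $\inf_h\Theta_h\le e^{-\nu N}<\gamma_0$. This proves the claim.

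For $f$ as in~\eqref{eq:ibp}, combining~\eqref{eq:ibp} and~\eqref{eq:control} gives
\[
\big|\E[Df(X_1)J_{0,1}\xi]\big|\le\big(\gamma\,\mathrm{Lip}_r(f)+C\|f\|_\infty\big)V(S_rx)\|\xi\|_{r,x}.
\]
Integrating along curves in $\cC$ yields $\mathrm{Lip}_r(P^r_1f)\le\gamma\,\mathrm{Lip}_r(f)+C\|f\|_\infty$. On a separable Riemannian manifold, possibly of infinite dimension, every Lipschitz function is a uniform limit of smooth functions whose Lipschitz constants exceed its own by arbitrarily little~\cite{AFLR07}. The estimate therefore extends to all bounded Lipschitz $f$, and iterating it proves the lemma.
\end{proof}

\end{document}
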